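# Scalar Conservation Laws Driven by Lévy Space-Time White Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a one-dimensional inviscid conservation law with convex flux, forced by an arbitrary Lévy space-time white noise. We prove that it has a weak solution if and only if $\int_0^1V(r)^{2/3}\,dr/r<\infty$, where $V$ is the truncated variance of the noise. Under this condition the entropy solutions for mollified noise converge strongly to a weak solution, which is characterised by a least flux property. In particular, the inviscid Burgers equation is solvable for $\alpha$-stable white noise for every $\alpha<2$, and has no weak solution for Gaussian white noise.

## 1. Introduction

This paper determines which space-time white noises can drive an inviscid conservation law. The model case is the Burgers equation on the circle $\mathbb T=\mathbb R/\mathbb Z$,
$$\partial_tu+\tfrac12\partial_x(u^2)=\dot L(t,x),\qquad u(0)=u_0,\tag{1.1}$$
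where $\dot L$ is an $\alpha$-stable white noise with $0<\alpha<2$. This force deposits Dirac masses at a dense set of points. For $\alpha\ge1$ their total variation is infinite in every open set, and there is no viscosity to smooth them.

Our main result, Theorem 3.2, shows that (1.1) nevertheless has a canonical square integrable solution for every $u_0\in L^1(\mathbb T)$. It applies to every strictly convex flux of power growth and every Lévy white noise, and its condition is necessary as well as sufficient.

The proof has three parts. Firstly, the Lax–Oleinik formula requires integrating the noise over the region to the left of a path, for all paths of finite action at once. We do this by chaining, using the martingale cotype of $L^p$ to sum over scales. Secondly, we show that the resulting value function solves the equation. The difficulty is that small scale oscillations could add a defect measure to the flux, and we exclude this by an estimate for broken paths. Finally, we show that any weak solution bounds the noise from one side on all regions with Lipschitz boundary. When the integral diverges, no such bound holds.

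The theory of randomly forced conservation laws was developed by E, Khanin, Mazel and Sinai [11], Feng and Nualart [12] and Debussche and Vovelle [8], among others, and for jump noise by Biswas, Karlsen and Majee [5]. In these works the noise is white in time and its increments are functions of $x$. Liu and Pierre [16] treated Dirac initial data, and Bakhtin, Cator and Khanin [2] a locally finite Poisson potential. Spatially rough Lévy noise has been studied for the viscous Burgers equation, see [6, 19, 20]. As far as we know, the solvability of the inviscid equation has remained open for every Lévy white noise of infinite variation.

Our estimates use several known ideas. The multiscale competition between bending a curve and collecting noise is due to Leighton and Shor [14], see also Talagrand [18]. Ding and Wirth [9] and Otto, Palmieri and Wagner [17] developed it for Gaussian fields, and [17] identifies the logarithmic divergence of the Gaussian variational problem. Our construction by triangles in Section 9 follows these works. In last passage percolation the same competition was used by Ganguly, Ginsburg and Nam [13], and Baslingker, Spivak and Virág [3] recently found the exact tail condition for linear growth. Our criterion is a counterpart of theirs for small compensated jumps. Chaining with truncation of jumps goes back to the sufficient conditions for set-indexed Lévy processes of Bass and Pyke [4], see also Adler and Feigin [1].

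Section 2 lists the assumptions, Section 3 states the main result and Section 4 states the auxiliary result on which it rests. Sections 5 and 6 give examples, and Sections 7–9 contain the proofs. An exponential inequality is recalled in the Appendix.

**Notation 1.1.** Functions on $\mathbb T$ are identified with periodic functions on $\mathbb R$. Lebesgue measure is denoted by $|\cdot|$, and $\mathcal D_k$ is the family of intervals $(j2^{-k},(j+1)2^{-k}]\subset(0,1]$. The positive constants $c,C$ may change from line to line.

## 2. Assumptions and Hypotheses

**Assumption 2.1.** The flux $f:\mathbb R\to\mathbb R$ is strictly convex, and $c|u|^m-C\le f(u)\le C(1+|u|^m)$ for some $m>1$.

Put $q=m/(m-1)$. Subtracting a constant from $f$ does not change the equation, so we may assume that its Legendre transform satisfies
$$c|v|^q\le f^*(v)\le C(1+|v|^q).$$
The action of a path $\gamma\in W^{1,q}(s,t)$ is $S(\gamma)=\int_s^tf^*(\dot\gamma)\,dr$.

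**Assumption 2.2.** $L$ is a Lévy white noise on $(0,\infty)\times\mathbb T$ with triplet $(b,\varsigma^2,\nu)$, where $\int(1\wedge z^2)\,\nu(dz)<\infty$. That is, for bounded Borel $\varphi$ with bounded support,
$$L(\varphi)=b\int\varphi+\varsigma W(\varphi)+\int_{|z|\le1}z\varphi\,d\tilde\eta+\int_{|z|>1}z\varphi\,d\eta .$$
Here $W$ is a Gaussian white noise, $\eta$ is an independent Poisson random measure with intensity $dt\,dx\,\nu(dz)$, and $\tilde\eta$ is its compensated version.

We denote the atoms of $\eta$ by $(t_i,x_i,z_i)$, with $x_i\in(0,1)$. Let $\Lambda(t,x)=L((0,t]\times(0,x])$ for $x\in[0,1]$, extended by $\Lambda(t,x+1)=\Lambda(t,x)+\Lambda(t,1)$. Then $\dot L=\partial_t\partial_x\Lambda$ is a random distribution, and $\langle\dot L,\varphi\rangle=L(\varphi)$ a.s. for each test function $\varphi$. Put
$$V(r)=\varsigma^2+\int_{|z|\le r}z^2\,\nu(dz).$$
Our criterion is
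$$\int_0^1V(r)^{2/3}\,\frac{dr}{r}<\infty.\tag{V}$$
It implies that $\varsigma=0$.

## 3. Weak Solutions of the Stochastic Conservation Law

We study the problem
$$\partial_tu+\partial_xf(u)=\dot L,\qquad u(0)=u_0\in L^1(\mathbb T).\tag{3.1}$$
The following notions are pathwise.

**Definition 3.1.** A *weak solution* of (3.1) is a function $u$, belonging to $L^m((0,T)\times\mathbb T)$ for every $T$, such that in the sense of distributions
$$u+\partial_x\int_0^tf(u)\,ds=u_0+\partial_x\Lambda .\tag{3.2}$$
It is *admissible* if $\int_0^tf(u)\,ds\le\int_0^tf(\tilde u)\,ds$ a.e. for every weak solution $\tilde u$.

By (3.2) there is at most one admissible solution. For smooth forces, admissibility singles out the entropy solution, because the viscosity solution of a convex Hamilton–Jacobi equation is the largest a.e. solution [15].

Let $h_0(x)=\int_0^xu_0$. Let $\rho_\varepsilon$ be a standard mollifier in $x$, and put $h_0^\varepsilon=\rho_\varepsilon*h_0$ and $\Lambda^\varepsilon=\rho_\varepsilon*\Lambda$. The entropy solution for the mollified data and noise is $u^\varepsilon=\partial_xh^\varepsilon$, where $h^\varepsilon$ is given by the classical Lax–Oleinik formula (see [11, 15])
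$$h^\varepsilon(t,x)=\Lambda^\varepsilon(t,x)+\inf_{\gamma(t)=x}\Big\{h_0^\varepsilon(\gamma(0))+S(\gamma)-\int_0^t\dot\gamma\,\partial_x\Lambda^\varepsilon(r,\gamma)\,dr\Big\}.\tag{3.3}$$
It satisfies $h^\varepsilon=h_0^\varepsilon+\Lambda^\varepsilon-\int_0^tf(u^\varepsilon)\,ds$.

**Theorem 3.2.** *Let Assumptions 2.1 and 2.2 hold.*

*(i) If* (V) *holds, then almost surely problem (3.1) has a unique admissible solution $u$ for every $u_0\in L^1(\mathbb T)$. It is adapted to the noise, and $u^\varepsilon\to u$ in $L^m((0,T)\times\mathbb T)$ for every $T$.*

*(ii) If* (V) *fails, then almost surely there is no open rectangle $B$ carrying Radon measures $u,g$ such that, for some constant $C$,*
$$\partial_tu+\partial_xg=\dot L\quad\text{and}\quad g\ge|u|-C\,dt\,dx\qquad\text{in }B.\tag{3.4}$$
*In particular, (3.1) has no weak solution for any $u_0$, and $\|u^\varepsilon\|_{L^m(B)}\to\infty$ for every $B$.*

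**Remark 3.3.** The criterion does not depend on the flux. Part (ii) assumes neither adaptedness nor an entropy condition. It does not exclude renormalised notions of solution in which the flux is no longer a measure.

## 4. An Auxiliary Existence Result

Let $1\ge r_n\downarrow0$, and suppose that $\varsigma=0$. Let $L^n$ be the noise obtained by deleting the compensated jumps of size at most $r_n$. It consists of locally finitely many atoms and the drift $b_n=b-\int_{r_n<|z|\le1}z\,\nu(dz)$. Its integral over the signed region between $0$ and a path $\gamma:[s,t]\to\mathbb R$ is
$$X^n_{s,t}(\gamma)=b_n\int_s^t\gamma\,dr+\sum_{s<t_i\le t,\ |z_i|>r_n}z_i\big(\lfloor\gamma(t_i)-x_i\rfloor+1\big).$$
We omit the subscripts $s,t$ when they are clear.

**Theorem 4.1.** *Assume* (V). *There is a sequence $r_n\downarrow0$ for which the following holds almost surely.*

*(a) The limit $X_{s,t}(\gamma)=\lim_nX^n_{s,t}(\gamma)$ exists for all $s<t$ and all $\gamma\in W^{1,q}(s,t)$. For every $T$ there are numbers $0<\delta_n\to0$ such that, for large $n$ and all $t\le T$,*
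$$|X_{s,t}(\gamma)-X^n_{s,t}(\gamma)|\le\delta_n\big(1+\|\gamma\|_\infty+S(\gamma)\big).$$

*(b) For almost every $s>0$ there are numbers $\delta_n\to0$ with the following property. Let $k\ge0$, $s_j=s+j2^{-k}$ and $x\in[0,1]$. For $1\le j\le2^k$, let $\gamma_j\in W^{1,q}(s_{j-1},s_j)$ satisfy $\gamma_j(s_j)=x$. Then, for large $n$ and uniformly in these data,*
$$\Big|\sum_j\big(X(\gamma_j)-X^n(\gamma_j)\big)\Big|\le\delta_n\Big(1+\sum_jS(\gamma_j)\Big).$$

Applied to constant paths, (a) gives a locally bounded version $\Lambda(t,x)=X_{0,t}(x)$ of the sheet. It is the locally uniform limit of the sheets of $L^n$.

## 5. Application I: The Burgers Equation with Stable Noise

For $\alpha$-stable noise with $\alpha<2$ and any skewness, $V(r)=cr^{2-\alpha}$. For Gaussian noise, $V$ is a positive constant. Theorem 3.2 therefore gives the following.

**Corollary 5.1.** *For every $\alpha\in(0,2)$, problem (1.1) has a unique admissible solution, which is the strong $L^2$ limit of the entropy solutions $u^\varepsilon$ on bounded time intervals. For $\alpha=2$ it has no weak solution.*

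## 6. Application II: Jump Noises Close to the Gaussian One

Let $a>1$, $\varsigma=0$ and $\nu(dz)=|z|^{-3}(\log(1/|z|))^{-a}1_{\{|z|<1/2\}}\,dz$. Then $V(r)=c(\log(1/r))^{1-a}$ for $r<1/2$.

**Corollary 6.1.** *For this noise, (3.1) has a weak solution if and only if $a>5/2$.*

All these noises have Blumenthal–Getoor index $2$ and, up to a constant, the covariance of Gaussian white noise. So neither quantity decides solvability.

## 7. Some Preliminary Results

### 7.1. Approximation by affine functions

For a bounded $\gamma:(0,1]\to\mathbb R$, let $e_I=\inf_\ell\sup_I|\gamma-\ell|$, the infimum being over affine functions. Put
$$\beta_k=\sum_{I\in\mathcal D_k}e_I,\qquad[\gamma]=\Big(\sum_{k\ge0}\beta_k^2\Big)^{1/2}.$$
The next lemma is a dyadic estimate of Dorronsoro type [10].

**Lemma 7.1.** *Let $1<p\le2$ and $n\ge0$. Suppose that $\gamma$ is absolutely continuous on each interval of $\mathcal D_n$ and takes the same value $x$ at all their right endpoints. Then $[\gamma]\le C_p\|\dot\gamma\|_{L^p}$, where $\dot\gamma$ is the a.e. derivative.*

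*Proof.* Let $p'=p/(p-1)$. By Hölder's inequality, $\sum_{I\in\mathcal D_k}\|\phi\|_{L^p(I)}\le2^{k/p'}\|\phi\|_{L^p}$ for any $\phi$.

If $k<n$ and $I\in\mathcal D_k$, then $e_I\le\sup_I|\gamma-x|\le2^{-n/p'}\|\dot\gamma\|_{L^p(I)}$. Hence $\beta_k\le2^{-(n-k)/p'}\|\dot\gamma\|_{L^p}$.

Now let $k\ge n$, and let $d_j=\mathbb E_{j+1}\dot\gamma-\mathbb E_j\dot\gamma$ be the dyadic martingale differences of $\dot\gamma$. On $I\in\mathcal D_k$, the difference between $\gamma$ and its chord is the sum over $j\ge k$ of the primitives of $d_j$. The $j$-th primitive vanishes on $2^{-j}\mathbb Z$, so it is bounded on $I$ by $2^{-j/p'}\|d_j\|_{L^p(I)}$. Therefore
$$\beta_k\le\sum_{j\ge k}2^{-(j-k)/p'}\|d_j\|_{L^p}.$$
Since $p\le2$, Minkowski's inequality and Burkholder's square function inequality [7] give $\sum_j\|d_j\|_{L^p}^2\le C_p\|\dot\gamma\|_{L^p}^2$. Young's convolution inequality completes the proof. ∎

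### 7.2. The chaining estimate

Let $(a_k)_{k\ge0}$ be positive numbers with
$$a_k/2\le a_{k+1}\le a_k,\qquad\Sigma:=\sum_ka_k^2\le1,$$
and put $\zeta_k=2^{-k}a_k^2$. Let $\mu$ be a finite measure on $\{|z|\le\zeta_0\}$ which vanishes near $0$ and satisfies
$$\int_{|z|\le\zeta_k}z^2\,\mu(dz)\le a_k^3,\qquad k\ge0.$$
Let $M$ be the compensated Poisson white noise on $(0,1]^2$ with Lévy measure $\mu$. Write $M_t(\gamma)=M(\{(r,y):r\le t,\ y\le\gamma(r)\})$.

**Proposition 7.2.** *There is a universal constant $C$ such that, with probability at least $1-C\sqrt\Sigma$,*
$$\sup_{t\le1}|M_t(\gamma)|\le C\sqrt\Sigma\,(1+[\gamma])\quad\text{for all Borel }\gamma:(0,1]\to[0,1].$$

*Proof.* Put $w_j=2^{-j}a_j$. A *code of depth $k$* assigns to each $I\in\mathcal D_j$, $j\le k$, an integer $n_I\ge1$ and an affine function $\ell_I$ whose values at the endpoints of $I$ lie in $w_j\mathbb Z$. We require that some $\gamma:(0,1]\to[0,1]$ satisfies
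$$|\gamma-\ell_I|\le n_Iw_j\quad\text{on }I,\text{ for all these }I.\tag{7.1}$$
Let $\ell_j$ be the function equal to $\ell_I$ on each $I\in\mathcal D_j$, and let $N_j=\sum_{I\in\mathcal D_j}n_I$.

We first count codes with given integers $n_I$. If $I\in\mathcal D_j$ has parent $\hat I$, then $|\ell_I-\ell_{\hat I}|\le(n_I+4n_{\hat I})w_j$ on $I$. So, given $\ell_{\hat I}$, there are at most $(11n_In_{\hat I})^2$ choices of $\ell_I$. For $I=(0,1]$ there are at most $(4n_I/a_0)^2$ choices. The number of codes is thus at most $a_0^{-2}\prod_I121\,n_I^6$.

Choose $C_0$ with $\sum_{n\ge1}121\,n^6e^{-C_0n}\le1$. To a code of depth $k$ attach the number
$$H_k=C_0\sum_{j\le k}N_j+2\log(1/a_0)+k+\Sigma^{-1/2}.$$
The sum of $e^{-H_k}$ over all codes of all depths is then at most $2e^{-1/\sqrt\Sigma}\le2\sqrt\Sigma$.

Let $M^k$ be the part of $M$ formed by the jumps with $|z|\le\zeta_k$. Let $Y^k=M^k-M^{k+1}$, and let $\bar Y^k$ be the compensated noise with the same atoms as $Y^k$ and marks $|z_i|$. For each code of depth $k$ we apply Lemma A.1, with $\zeta=\zeta_k$, $v=a_k^3$ and $H=H_k$, to two integrals:

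- the integral of $1_{\{y\le\ell_k\}}-1_{\{y\le\ell_{k-1}\}}$ against $M^k$, where $\ell_{-1}=0$;
- the integral against $\bar Y^k$ of the indicator of the tube $U_k=\bigcup_{I\in\mathcal D_k}\{r\in I,\ |y-\ell_I(r)|\le n_Iw_k\}$.

All the resulting bounds hold simultaneously with probability at least $1-8\sqrt\Sigma$. We work on this event.

Fix $\gamma$ with $[\gamma]<\infty$. Rounding nearly optimal affine approximations gives functions $\ell_I$ satisfying (7.1) with $n_I\le3+e_I/w_j$. Hence
$$N_j\le2^j(3+\beta_j/a_j),\qquad|U_j|\le2^{1-j}(3a_j+\beta_j).$$
Since $M^k=0$ for large $k$, we have the finite decomposition
$$M_t(\gamma)=M^0_t(\ell_0)+\sum_{k\ge1}\big(M^k_t(\ell_k)-M^k_t(\ell_{k-1})\big)+\sum_{k\ge0}\big(Y^k_t(\gamma)-Y^k_t(\ell_k)\big).$$

Put $A_k=a_k(a_k+\beta_k)$, and note that $v/\zeta_k=2^ka_k$. The first term is at most $a_0+\zeta_0H_0$ in absolute value. The region between $\ell_k$ and $\ell_{k-1}$ lies in $U_k\cup U_{k-1}$, so the $k$-th term of the first sum is at most $C(A_k+A_{k-1})+\zeta_kH_k$.

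The region between $\gamma$ and $\ell_k$ lies in $U_k$. Moreover, $\int_{\zeta_{k+1}<|z|\le\zeta_k}|z|\,d\mu\le a_k^3/\zeta_{k+1}\le8\cdot2^ka_k$. Hence
$$|Y^k_t(\gamma)-Y^k_t(\ell_k)|\le\bar Y^k(U_k)+16\cdot2^ka_k|U_k|\le CA_k+\zeta_kH_k .$$

Finally, $\zeta_kN_j\le3\cdot2^{j-k}A_j$ for $j\le k$, and $a_0\le\sqrt\Sigma$. Therefore $\sum_k\zeta_kH_k\le C\sum_kA_k+C\sqrt\Sigma$. Since $\sum_kA_k\le\Sigma+\sqrt\Sigma\,[\gamma]$, the proposition follows. ∎

## 8. Proof of Theorem 4.1

By (V) and monotonicity, $\sum_kV(2^{-k})^{2/3}<\infty$. The sequence
$$\bar a_k=\max_{j\le k}2^{j-k}\big(V(2^{-j})^{1/3}+2^{-j}\big)$$
is square summable, and $\bar a_k/2\le\bar a_{k+1}\le\bar a_k$. Choose $\theta_n\in(0,1]$ with $\sum_k(\bar a_k\wedge\theta_n)^2\le4^{-n}$. Then choose $r_n\downarrow0$ with $r_n\le\theta_n^2$ and $V(r_n)\le\theta_n^3$.

On any time window $(s,s+1]$, Proposition 7.2 applies to $M=L^{n+1}-L^n$ with $a_k=\bar a_k\wedge\theta_n$. By the Borel–Cantelli lemma, for each $s$, almost surely
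$$\sup_t|M_t(\gamma)|\le C2^{-n}(1+[\gamma])\tag{8.1}$$
for all large $n$ and all $\gamma$ with values in $[0,1]$. The good event in Proposition 7.2 is defined by countably many inequalities, jointly measurable in $s$ and $\omega$. By Fubini's theorem, almost surely (8.1) holds for every integer $s$ and for almost every $s>0$.

Let $\gamma$ be a real-valued function on the window which, after translation in time, is as in Lemma 7.1. Put $\gamma^l=((\gamma-l)\vee0)\wedge1$ for $l\in\mathbb Z$. These functions are again as in Lemma 7.1, and
$$X^{n+1}_{s,t}(\gamma)-X^n_{s,t}(\gamma)=\sum_{l\ge0}M_t(\gamma^l)-\sum_{l<0}\big(M_t(1)-M_t(\gamma^l)\big).$$
At most $2\|\gamma\|_\infty+2$ terms are nonzero. With $p=q\wedge2$, Lemma 7.1 gives $[\gamma^l]\le C(1+\|\dot\gamma^l\|_{L^p}^p)$. Also $\sum_l\|\dot\gamma^l\|_{L^p}^p=\|\dot\gamma\|_{L^p}^p$. Thus
$$|X^{n+1}_{s,t}(\gamma)-X^n_{s,t}(\gamma)|\le C2^{-n}\big(1+\|\gamma\|_\infty+\|\dot\gamma\|_{L^p}^p\big),$$
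and this is summable in $n$.

For (a), split the time interval at the integers, extend each piece of $\gamma$ by constants to a full window, and use $|v|^p\le C(1+f^*(v))$. For (b), let $\gamma=\gamma_j$ on $(s_{j-1},s_j]$ and note that $\|\gamma\|_\infty\le1+\|\dot\gamma\|_{L^1}$. ∎

## 9. Proof of Theorem 3.2

Steps (I)–(IV) prove part (i). In them we assume (V) and fix a realisation for which Theorem 4.1 holds.

Call a path on $[s,t]$ *free* if $\gamma(t_i)\notin x_i+\mathbb Z$ for all atoms with $s<t_i\le t$. All but countably many translates $\gamma+y$ of any path are free. Put
$$J_t(\gamma)=h_0(\gamma(0))+S(\gamma)+X_{0,t}(\gamma),$$
$$h(t,x)=\inf\{J_t(\gamma):\gamma\text{ free},\ \gamma(t)=x\},\qquad F=h_0+\Lambda-h.$$
The function $F$ is periodic in $x$.

By Theorem 4.1(a), $J_t$ is continuous in $W^{1,q}$ at every free path. Hence, for each $t$ and all but countably many $x$, the infimum can be restricted to the paths $\pi-\pi(t)+x$, with $\pi$ in a fixed countable dense family. So $h$ has a jointly measurable adapted version.

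**Step (I).** *$F$ is essentially bounded on $(0,T)\times\mathbb T$ for every $T$, and $\|F(t)\|_{L^\infty}\to0$ as $t\to0$.*

*Proof.* Constant paths give $F(t,x)\ge-tf^*(0)$ for a.e. $x$. If $\gamma(t)=x\in[0,1]$, then $\|\gamma-x\|_\infty\le Ct^{1/m}S(\gamma)^{1/q}$. By Theorem 4.1(a),
$$J_t(\gamma)-h_0(x)-\Lambda(t,x)\ge S(\gamma)-C\delta_n(1+S(\gamma))-D,$$
where $D=|h_0(\gamma(0))-h_0(x)|+|X^n(\gamma)-X^n(x)|$. Take $n$ so large that $C\delta_n\le1/2$. Since $D\le C_n(1+\|\gamma-x\|_\infty)$, the function $F$ is bounded above.

Before the first atom of $L^n$, uniform continuity of $h_0$ gives $D\le\delta_n+C_n\|\gamma-x\|_\infty$. Young's inequality then yields $F\le C\delta_n+C_nt$. Let $t\to0$ and then $n\to\infty$. ∎

**Step (II).** *The distribution $u=\partial_xh$ belongs to $L^m((0,T)\times\mathbb T)$ for every $T$, and $g=\partial_tF$ is a measure with $g\ge f(u)\,dt\,dx$.*

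*Proof.* Fix $v\in\mathbb R$ and $\tau>0$. Let $\gamma_{t,x}$ be the segment of slope $v$ on $[t,t+\tau]$ starting at $x$. It is free for a.e. $(t,x)$, and then
$$h(t+\tau,x+v\tau)-h(t,x)\le\tau f^*(v)+X(\gamma_{t,x}).$$
Let $0\le\varphi\in C_c^\infty((0,\infty)\times\mathbb R)$ and $\psi_\tau(t,x)=\int_0^\tau\varphi(t-r,x-vr)\,dr$. Then
$$\iint\varphi\,X(\gamma_{t,x})\,dx\,dt=-\iint\Lambda\,\partial_t\psi_\tau\,dx\,dt .$$
For $L^n$ this is Fubini's theorem, and it passes to the limit by Theorem 4.1(a). Since $\psi_\tau/\tau\to\varphi$ in $C^1$, dividing by $\tau$ and letting $\tau\to0$ gives
$$g\ge vu-f^*(v)\qquad\text{for every }v\in\mathbb R,$$
in the sense of distributions.

Taking $v=0$ and $v=1$ shows that $g$ and $u$ are measures. Their singular parts satisfy $g^s\ge vu^s$ for all $v$, so $u^s=0$ and $g^s\ge0$. The supremum over rational $v$ gives $g\ge f(u)$. By Step (I), $g$ has finite mass on $(0,T)\times\mathbb T$, so $u\in L^m$ there. ∎

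**Step (III).** *We have $g=f(u)\,dt\,dx$, and $u$ is a weak solution.*

*Proof.* For a.e. $t$, the function $h(t,\cdot)$ agrees a.e. with an absolutely continuous function $\bar h(t,\cdot)$. Translating a free path and using the continuity of $J_t$, we obtain
$$J_t(\gamma)\ge\bar h(t,\gamma(t))\qquad\text{for every free }\gamma.\tag{9.1}$$

Fix $\theta\in(0,1/2)$ and put
$$G_\tau(t,x)=\sup_{v\in\mathbb R}\Big\{\frac{\bar h(t,x)-\bar h(t,x-v\tau)}{\tau}-(1-\theta)f^*(v)\Big\}.$$
The difference quotient is bounded by $|v|\,u^\sharp(t,x)$, where $u^\sharp$ is the Hardy–Littlewood maximal function of $u$ in $x$. Hence $-f^*(0)\le G_\tau\le C(u^\sharp)^m$, and at almost every point the supremum can be restricted to a bounded set of $v$ independent of $\tau$. By Lebesgue differentiation and dominated convergence,
$$G_\tau\to G:=(1-\theta)f\big(u/(1-\theta)\big)\quad\text{in }L^1((0,T)\times\mathbb T).$$
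With $\tau=2^{-k}$ and $s_j=s+j\tau$, continuity of translations in $L^1$ gives
$$\tau\sum_{j=1}^{2^k}\int_{\mathbb T}G_\tau(s_{j-1},x)\,dx\longrightarrow\int_s^{s+1}\!\!\int_{\mathbb T}G\,dx\,dt\tag{9.2}$$
in $L^1_{\rm loc}(ds)$. Along a subsequence, (9.2) holds for a.e. $s$.

Fix $s$ such that (9.2) and Theorem 4.1(b) hold and $\bar h(s_j,\cdot)$ exists for all $j,k$. Fix $x\in(0,1)$, different from every $x_i$, with $h(s_j,x)=\bar h(s_j,x)$ for all $j,k$. For each $j\geq1$ choose a free path ending at $(s_j,x)$ which is optimal up to $\tau^2$. Let $\gamma_j$ be its restriction to $[s_{j-1},s_j]$. By (9.1) and Jensen's inequality,
$$\begin{aligned}h(s_j,x)+\tau^2&\ge\bar h(s_{j-1},\gamma_j(s_{j-1}))+S(\gamma_j)+X(\gamma_j)\\&\ge h(s_{j-1},x)-\tau G_\tau(s_{j-1},x)+\theta S(\gamma_j)+X(\gamma_j).\end{aligned}$$
Summing over $j$ and writing $\bar S=\sum_jS(\gamma_j)$, we get
$$F(s+1,x)-F(s,x)\le\tau\sum_jG_\tau(s_{j-1},x)+\tau-\theta\bar S+E,$$
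where $E=\big|\sum_j\big(X(\gamma_j)-X_{s_{j-1},s_j}(x)\big)\big|$.

Take $n$ large with $\delta_n\le\theta/2$. The point $x$ is at positive distance from the finitely many atoms of $L^n$ in the window. So the analogue of $E$ for $X^n$ is at most
$$C_{n,x}\max_j\|\gamma_j-x\|_\infty\le C_{n,x}\tau^{1/m}\bar S^{1/q}.$$
Theorem 4.1(b), applied to the paths $\gamma_j$ and to constant paths, now gives
$$E-\theta\bar S\le C\theta-\tfrac\theta2\bar S+C_{n,x}\tau^{1/m}\bar S^{1/q}\le C\theta+C_{n,x,\theta}\,\tau .$$
We let $\tau\to0$ for fixed $x$ and then integrate in $x$. Fatou's lemma and (9.2) yield
$$\int_{\mathbb T}\big(F(s+1,x)-F(s,x)\big)\,dx\le\int_s^{s+1}\!\!\int_{\mathbb T}G\,dx\,dt+C\theta .$$

For a.e. $s$ the left side equals $g((s,s+1)\times\mathbb T)$. Letting $\theta\to0$ along a sequence shows that the nonnegative measure $g-f(u)\,dt\,dx$ vanishes on almost every window. Hence it is zero. By Step (I), $F=\int_0^tf(u)\,ds$, and differentiation in $x$ gives (3.2). ∎

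**Step (IV).** *The solution $u$ is admissible, and $u^\varepsilon\to u$.*

*Proof.* Integration by parts for $L^n$, followed by passage to the limit, rewrites (3.3) as
$$h^\varepsilon(t,x)=\inf_{\gamma(t)=x}\int\rho_\varepsilon(y)J_t(\gamma-y)\,dy .$$
Since $J_t$ is continuous at free paths, $\limsup_{\varepsilon\to0}h^\varepsilon\le h$.

Let $\tilde u$ be any weak solution and put $\tilde h=h_0+\Lambda-\int_0^tf(\tilde u)\,ds$, so that $\partial_x\tilde h=\tilde u$. Along any path,
$$\frac{d}{dr}(\rho_\varepsilon*\tilde h-\Lambda^\varepsilon)(r,\gamma)=\dot\gamma\,(\rho_\varepsilon*\tilde u)-\rho_\varepsilon*f(\tilde u)-\dot\gamma\,\partial_x\Lambda^\varepsilon\le f^*(\dot\gamma)-\dot\gamma\,\partial_x\Lambda^\varepsilon .$$
By (3.3), $\rho_\varepsilon*\tilde h\le h^\varepsilon$. Hence $\tilde h\le h$ a.e., which is admissibility.

For $\tilde u=u$ we obtain $\rho_\varepsilon*h\le h^\varepsilon$. Constant paths give $h^\varepsilon\le h_0^\varepsilon+\Lambda^\varepsilon+tf^*(0)$. So $h^\varepsilon\to h$ a.e. and locally boundedly. With $d\lambda=(T-t)\,dt\,dx$ on $(0,T)\times\mathbb T$, it follows that $\int f(u^\varepsilon)\,d\lambda\to\int f(u)\,d\lambda$ and that $u^\varepsilon\to u$ weakly in $L^m(\lambda)$.

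The right derivative $f'_+(u)$ belongs to $L^q$. Thus the nonnegative functions $f(u^\varepsilon)-f(u)-f'_+(u)(u^\varepsilon-u)$ tend to $0$ in $L^1(\lambda)$. By strict convexity, $u^\varepsilon\to u$ in measure. Scheffé's lemma gives $f(u^\varepsilon)\to f(u)$ in $L^1(\lambda)$, and Assumption 2.1 gives $u^\varepsilon\to u$ in $L^m(\lambda)$. Since $T$ is arbitrary, part (i) is proved. ∎

From now on suppose that (V) fails. It suffices to treat a fixed rectangle $B\subset(0,\infty)\times(0,1)$ with rational corners. Fix a closed square $Q=I_0\times[y_0,y_0+l]\subset B$, where $|I_0|=l$. For a path $\gamma$ in $Q$, put
$$\Gamma(\gamma)=L(\{t\in I_0,\ y_0<y\le\gamma(t)\}).$$

**Step (V).** *There is a countable deterministic family $\mathcal P$ of $1$-Lipschitz paths in $Q$, equal to $y_0$ at both endpoints, such that $\inf_{\mathcal P}\Gamma=-\infty$ almost surely.*

*Proof.* The drift and the jumps with $|z|>1$ change $\Gamma$ by an amount bounded uniformly in $\gamma$. So we may assume that $L$ is centred, with variance $V(1)$ per unit area.

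Put $\tau_k=16^{-k}l$ and $a_k=V(256^{-k})^{1/3}$. The sequence $a_k$ is nonincreasing and $\sum_ka_k^2=\infty$. The sum still diverges when restricted to those $k$ with $a_k\ge1/k$. Given integers $R\ge a_1^2$ and $k_0\ge1$, choose a finite set $\mathcal K$ of such indices $k\ge k_0$ with $R\le\sum_{\mathcal K}a_k^2\le2R$. Put $\sigma_k=a_k/\sqrt{32R}$, so that $\sum_{\mathcal K}\sigma_k^2\le1/16$.

Start from $\gamma\equiv y_0$ and go through $k\in\mathcal K$ in increasing order. At stage $k$, divide $I_0$ into intervals $I$ of length $\tau_k$. The current path is affine on each of them. Call $I$ *active* if $|\dot\gamma|\le1/2$ on $I$. For active $I$ let $\psi_I(t)=\sigma_k\operatorname{dist}(t,\partial I)$, and define a triangle and its core by
$$T_I=\{t\in I,\ 0<y-\gamma(t)\le\psi_I(t)\},$$
$$K_I=\{t\text{ in the middle half of }I,\ \sigma_k\tau_k/12<y-\gamma(t)\le\sigma_k\tau_k/6\}\subset T_I .$$
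Replace $\gamma$ by $\gamma+\psi_I$ on $I$ exactly when $L(K_I)<0$.

All slopes remain at most $3/4$ in absolute value, and the path stays in $Q$. Since $\dot\psi_I$ has mean zero on $I$, we always have $\int\dot\gamma^2\le l/16$. So the active intervals cover at least three quarters of $I_0$ at each stage.

The stages after $k$ raise the path by at most $\sigma_k\tau_k/30$ in total. Hence all later triangles avoid $K_I$, whether or not $\psi_I$ was added. Given the earlier decisions, the noise on the triangles of the current stage therefore has its original law. The contributions $1_{\{L(K_I)<0\}}L(T_I)$ to $\Gamma$ are conditionally independent, with mean $-\frac12\mathbb E|L(K_I)|$ and variance at most $V(1)|T_I|$.

Let $Z$ be the part of $L(K_I)$ formed by the Gaussian component and the compensated jumps of size at most $256^{-k}$. Its variance is $\varrho_k^2=a_k^3\sigma_k\tau_k^2/24$, so that
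$$\varrho_k=cR^{-1/4}a_k^2\tau_k.$$
Since $a_k\ge1/k$, we have $\varrho_k\ge256^{-k}$ once $k_0$ is large in terms of $R$ and $l$. Then $\mathbb EZ^4\le4\varrho_k^4$. By Jensen's and Hölder's inequalities,
$$\mathbb E|L(K_I)|\ge\mathbb E|Z|\ge(\mathbb EZ^2)^{3/2}(\mathbb EZ^4)^{-1/2}\ge\varrho_k/2 .$$

The sum of all the conditional means is thus at most $-c\,lR^{-1/4}\sum_{\mathcal K}a_k^2\le-c\,lR^{3/4}$. The fluctuation at stage $k$ has $L^2(\Omega)$ norm at most $(V(1)\tau_k)^{1/2}$, and these norms sum to $O(4^{-k_0})$. Hence the final path satisfies $\Gamma\le-\frac12c\,lR^{3/4}$ with probability tending to $1$ as $k_0\to\infty$.

For each pair $(R,k_0)$ only finitely many paths can arise. Let $\mathcal P$ consist of all of them, and let $R\to\infty$. ∎

**Step (VI).** *Part (ii) holds.*

*Proof.* Fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on $Q$. Extend $\gamma\in\mathcal P$ by $y_0$ outside $I_0$, and let $\vartheta_\varepsilon$ be a space-time mollification of $1_{\{x>\gamma(t)\}}$. Then
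$$0\le\vartheta_\varepsilon\le1,\qquad|\partial_t\vartheta_\varepsilon|\le\partial_x\vartheta_\varepsilon,\qquad\int\partial_x\vartheta_\varepsilon\,dx=1.$$
As $\varepsilon\to0$, we have $\langle\dot L,\chi\vartheta_\varepsilon\rangle\to L(\chi1_{\{x>y_0\}})-\Gamma(\gamma)$ in probability. Since $\mathcal P$ is countable, almost surely this convergence holds along a subsequence for every $\gamma\in\mathcal P$.

Suppose that $(u,g)$ satisfies (3.4) for such a realisation. Then $\partial_t\vartheta_\varepsilon\,du+\partial_x\vartheta_\varepsilon\,dg\ge-C\,\partial_x\vartheta_\varepsilon\,dt\,dx$. Testing the equation with $\chi\vartheta_\varepsilon$ gives
$$\langle\dot L,\chi\vartheta_\varepsilon\rangle\le\int|\partial_t\chi|\,d|u|+\int|\partial_x\chi|\,d|g|+C\iint\chi\,\partial_x\vartheta_\varepsilon\,dx\,dt .$$
The right side is bounded independently of $\gamma$ and $\varepsilon$. Thus $\Gamma$ is bounded below on $\mathcal P$, which by Step (V) has probability zero.

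Finally, $f(u)\ge|u|-C$, so a weak solution satisfies (3.4) with $g=f(u)$. If $u^\varepsilon$ were bounded in $L^m(B)$ along a sequence $\varepsilon\to0$, a weak* limit point of $(u^\varepsilon,f(u^\varepsilon))$ would satisfy (3.4) as well. This completes the proof of Theorem 3.2. ∎

## Appendix A. An Exponential Inequality

**Lemma A.1.** *Let $Y$ be a compensated Poisson white noise on $(0,1]^2$ whose Lévy measure $\mu$ is carried by $[-\zeta,\zeta]$ and satisfies $\int z^2\,d\mu\le v$. If $\phi$ is deterministic and $|\phi|\le1$, then for $H>0$,*
$$\mathbb P\Big(\sup_{t\le1}|Y(\phi1_{\{r\le t\}})|>\frac v\zeta\int|\phi|+\zeta H\Big)\le2e^{-H}.$$

*Proof.* The process $\exp\big(\pm Y(\phi1_{\{r\le t\}})/\zeta-\kappa_t\big)$ is a martingale, where $\kappa_t$ is the integral of $e^{\pm z\phi/\zeta}-1\mp z\phi/\zeta$ against $\mu(dz)\,dy\,dr$ over $\{r\le t\}$. Since $e^a-1-a\le a^2$ for $|a|\le1$, we have $\kappa_t\le v\zeta^{-2}\int|\phi|$. Doob's inequality gives the claim. ∎
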